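\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1]{\par\medbreak\noindent{\bf #1}\quad}

\begin{document}

\title{Heat Trace Asymptotics on Singular Real Analytic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\R^N$ be a bounded subanalytic surface with an induced metric, for instance the smooth part of a compact real analytic surface with arbitrary singularities, or a plane domain with corners and cusps. We prove:
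\begin{enumerate}
\item The Dirichlet and Neumann heat traces of $M$ have complete asymptotic expansions in powers of $t$ and $\log t$. The zeta functions are meromorphic in the whole plane.
\item For analytic surfaces with isolated singularities the same holds on forms of every degree, and the second term of the expansion detects horns and their largest exponent.
\item Statement 1 is false for threefolds.
\end{enumerate}
The proof combines a crude parametrix with the rectilinearization of subanalytic functions.
\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian manifold the trace of the heat operator has a complete asymptotic expansion as $t\to0$. Spectral zeta functions, determinants and the local index theorem all rest on this fact. Cheeger \cite{Ch} showed that it survives conical singularities, and it is a basic question whether it survives the singularities of analytic sets, equipped with the metric they inherit from the ambient space. Br\"uning and Lesch \cite{BL} proved this for complex algebraic curves. For real analytic surfaces with isolated singularities, Grieser \cite{G} determined the local geometry and proved that the spectrum is discrete. In this paper we establish the complete expansion for all real analytic surfaces.

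Throughout, \emph{subanalytic} means globally subanalytic. Let $M\subset\R^N$ be a smooth two-dimensional submanifold which is bounded and subanalytic, and let $g$ be the metric induced on $M$ by a real analytic Riemannian metric on $\R^N$. Nothing is assumed about the way $M$ approaches $\overline M\setminus M$. Let $\Delta\geq0$ be the Dirichlet or the Neumann Laplacian, i.e.\ the operator defined by the form $\int|du|^2$ on $H^1_0(M)$ or on $H^1(M)$. Its spectrum $(\lambda_j)$ is discrete, and we put
$$\Theta(t)=\sum_j e^{-t\lambda_j},\qquad \zeta(s)=\sum_{\lambda_j>0}\lambda_j^{-s}.$$

Apart from boundary curves, $M$ has finitely many ends. To first approximation each of them has the metric
$$dr^2+a^2r^{2\gamma}d\theta^2,\qquad a>0,\quad\gamma\in\Q,\quad \gamma\geq1,$$
where $\theta$ runs through a circle or an interval (Lemma \ref{lnormal}). For a circle one speaks of a \emph{cone} if $\gamma=1$ and of a \emph{horn} if $\gamma>1$; for an interval, of a corner or a cusp. Let $\Lambda\subset\R$ be the $\Q$-vector space spanned by $1$ and the numbers $\pi/\beta$, where $\beta$ runs through the angles of the cones and corners.

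\begin{theorem}\label{tmain}
For every $(M,g)$ as above, and for both boundary conditions, there is an asymptotic expansion
\begin{equation}\label{eqmain}
\Theta(t)\sim\sum_{\nu\in A}\ \sum_{k=0}^{k_\nu}C_{\nu,k}\,t^{\nu}(\log t)^k\qquad(t\to0),
\end{equation}
where $A\subset\Lambda\cap[-1,\infty)$ has no finite accumulation point. Derivatives of $\Theta$ have the differentiated expansions. The function $\zeta$ continues meromorphically to $\C$, and all its poles lie in $\Lambda$.
\end{theorem}

In particular a zeta-regularized determinant of $\Delta$ is defined, by the linear term of the Laurent series of $\zeta$ at $0$. The theorem covers the smooth part of any compact real analytic surface, even if the singular set contains curves, and all bounded semianalytic plane domains.

\pf{Example} The surface $y^2=(z^2-x^2+z^3)(x^2+z^2)^k$, $k\geq1$, has two conical ends at the origin. Each is folded along two curves, on which the Gauss curvature has size $r^{-2k-1}$. For the metrics treated by the calculus of conic singularities the curvature is $O(r^{-2})$. In general there may be any number of such folds, on nested scales, in cones as well as in horns. This is the main difficulty in Theorem \ref{tmain}.
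\medbreak

Next let $X\subset\R^N$ be a compact real analytic surface with isolated singularities, and let $M=X_0$ be its smooth part. This is the setting of \cite{G}, where the Hodge Laplacian is shown to have a natural self-adjoint realization.

\begin{cor}\label{cforms}
The conclusions of Theorem \ref{tmain} hold for the Hodge Laplacian of $X_0$ in each degree.
\end{cor}

Horns are visible in the expansion. We call $l$ the \emph{length coefficient} of a horn if its cross-section at distance $r$ from the tip has length $\sim lr^\gamma$.

\begin{theorem}\label{thorn}
Let $M=X_0$. If $X$ has no horn, then $\Area(X)/4\pi t$ is the only term of \eqref{eqmain} with $\nu<0$. Otherwise let $\gamma>1$ be the largest exponent of a horn, and let $l_1,\dots,l_m$ be the length coefficients of the horns with this exponent. Then, for some $c>0$,
$$\Theta(t)=\frac{\Area(X)}{4\pi t}+c_\gamma\sum_{i=1}^m l_i^{-1/\gamma}\;t^{-\frac12+\frac1{2\gamma}}\,\bigl(1+O(t^c)\bigr).$$
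Here $c_\gamma=\frac{2^{1/\gamma}}{2\pi\gamma}\,\Gamma\bigl(\frac12+\frac1{2\gamma}\bigr)\,\zeta_R\bigl(1+\frac1\gamma\bigr)$, and $\zeta_R$ is Riemann's zeta function.
\end{theorem}

So the spectrum determines whether $X$ has a horn and, if it does, the largest exponent. Finally, the dimension in Theorem \ref{tmain} cannot be raised.

\begin{theorem}\label{tthree}
There is a compact real algebraic threefold with isolated singularities, with the metric induced by Euclidean space, for which the zeta function of the Friedrichs Laplacian has no meromorphic continuation to any half-plane $\Re s>-\eps$, $\eps>0$. In particular its heat trace has no expansion of the form \eqref{eqmain}.
\end{theorem}

\pf{Outline of the proofs:}
We make no attempt to resolve the scales on which the curvature concentrates. Put $h=\sqrt t$. On regions slightly larger than $h$ the metric agrees, up to a factor $1+O(h^c)$, with that of a plane, a cone, a cylinder or the tip of a horn (Section \ref{secmetric}). This is only an $L^\infty$ statement. It suffices, however, to patch the explicit model resolvents into a parametrix whose error has norm $O(h^c)$ on $H^1$ (Section \ref{secpar}). Finitely many terms of the Neumann series then give the trace of $(1+h^2\Delta)^{-2}$ to any prescribed order.

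Each term is a limit of integrals, in many variables, of functions built from subanalytic functions by logarithms, powers and smooth operations. We call such functions tame. Rectilinearization, applied to the integrand as a whole, finds all the relevant scales and continues the Mellin transform in $h$ (Section \ref{sectame}). The steps are put together in Section \ref{secmain}.

Theorem \ref{thorn} follows by comparison with flat tori, using the integrability of the curvature (Section \ref{sechorn}). The threefold of Theorem \ref{tthree} has two sheets joined by thin necks of logarithmic capacity (Section \ref{secthree}).

\pf{Further remarks and related work:}
Complete expansions were known for conic metrics that are regular in polar coordinates \cite{Ch,BS}, for complex curves \cite{BL}, and for curvilinear polygons without cusps \cite{NRS}; see \cite{LS} for recent work on the coefficients. Gell-Redman and Swoboda \cite{GS} treat horns, and cusp edges in any dimension, if $\gamma\geq3$ and the metric is a polyhomogeneous perturbation of the model. Fractional powers caused by plane cusps go back to Stewartson and Waechter \cite{SW}. The preprint of Pliakis \cite{Pl} states an expansion for analytic hypersurfaces with an isolated singularity; we do not use it. Zeta functions with logarithmic singularities are known on cones for extensions other than that of Friedrichs \cite{KLP}.

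Lemma \ref{lnormal}(a) is essentially Grieser's normal form \cite{G}; we prove it because we need boundaries and additional information on the coordinates. Continuing a Mellin transform by resolution of singularities is the method of Bernstein--Gel'fand \cite{BG} and Atiyah \cite{A}, applied in \cite{G} to the length of cross-sections. The patching in Section \ref{secpar} is a form of the IMS localization formula.

Our proof gives no bound for $k_\nu$. It also leaves open whether irrational exponents really occur when some $\beta/\pi$ is irrational.

\section{The heat expansion}\label{secmain}

Here we deduce Theorem \ref{tmain} and Corollary \ref{cforms} from two propositions whose proofs are given later. For standard facts on subanalytic sets we refer to \cite{DM}. The letters $C,c$ denote positive constants that may change, and $f\asymp f'$ means $cf\leq f'\leq Cf$.

We first remove the boundary. Choose a subanalytic triangulation of $\overline M$, compatible with $M$ and analytic on the open simplices. By \cite{Pa}, each closed triangle is a $C^1$ submanifold with boundary outside finitely many boundary points. A \emph{glued surface} $V$ is a closed surface obtained from finitely many copies of these triangles by identifying copies of the same edge in pairs. Let $\Sigma\subset V$ be the finite set of vertices and exceptional points. Then $V\setminus\Sigma$ is a Lipschitz manifold with metric $g$. From now on $\Delta$ denotes the operator of the form $\int|du|^2$ on $H^1(V\setminus\Sigma)$.

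Glue the triangles along the edges that lie in $M$, and double the result along the remaining edges. This gives a glued surface with an isometric involution $\iota$. Since $\Sigma$ has capacity zero (Lemma \ref{lcount}), the Neumann and Dirichlet Laplacians of $M$ are the even and the odd part of $\Delta$.

\begin{dfn}
The \emph{tame} functions on a subanalytic manifold form the smallest algebra of almost everywhere defined functions which contains
\begin{enumerate}
\item[(a)] all subanalytic functions, and $\log\varphi$ and $\varphi^\nu$ for subanalytic $\varphi>0$ and $\nu\in\Lambda$;
\item[(b)] $G(f_1,\dots,f_k)$, whenever the $f_i$ are bounded and tame and $G\in C^\infty(\R^k)$.
\end{enumerate}
A meromorphic function on $\C$ is \emph{admissible} if its poles lie in $\Lambda$ and it grows at most polynomially as $|\Im z|\to\infty$ in each vertical strip.
\end{dfn}

\begin{prop}\label{pmellin}
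Let $f(h,\eps,x)$ be tame on an open subanalytic set $\Omega\subset(0,h_0)\times(0,1)\times\R^n$, on which $|x|+|f|\leq C(h\eps)^{-C}$. Let $F(h,\eps)=\int f\,dx$. Suppose that $|F(h,\eps)|\leq Ch^{-C}$, and that $F(h,\eps)\to F_0(h)$ as $\eps\to0$, for each $h$. Then $\int_0^{h_0}h^{z-1}F_0(h)\,dh$ continues from large $\Re z$ to an admissible function.
\end{prop}

For small $h>0$ let $\E$ be $H^1(V\setminus\Sigma)$ with the inner product
$$q(u,v)=\int h^2\langle du,dv\rangle+uv .$$
The map $Du=(h\,du,u)$ embeds $\E$ isometrically in $L^2(T^*V\oplus\R)$. Let $e$ be the inclusion of $L^2(V)$ as the second summand, and let $j=e^*D$ be the inclusion $\E\to L^2(V)$. With Hilbert space adjoints we have
$$D^*D=1,\qquad R:=(1+h^2\Delta)^{-1}=jj^* .$$
Let $r$ be the distance to $\Sigma$ in the sense of Section \ref{secmetric}, and let $1_\eps$ be multiplication by the characteristic function of $\{r>\eps\}$.

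\begin{prop}\label{ppar}
For small $h$ there are self-adjoint operators $S$ and $S_\eps$, $0<\eps<1$, on $\E$ with the following properties.
\begin{enumerate}
\item[(a)] $\|S-1\|\leq Ch^c$.
\item[(b)] $0\leq S_\eps\leq S$, and $S_\eps\to S$ strongly as $\eps\to0$.
\item[(c)] In a subanalytic orthonormal frame, the kernel of $Q_\eps=1_\eps DS_\eps D^*1_\eps$ is a finite sum of integrals $\int f(h,\eps,x,x',\xi)\,d\xi$. Each $f$ is tame on a subanalytic set on which $|\xi|+|f|\leq C(h\eps)^{-C}$.
\end{enumerate}
\end{prop}

\pf{Proof of Theorem \ref{tmain}}
Let $\Pi=(1\pm\iota)/2$ and $Z(h)=\Tr\Pi R^2$. We first show that $\int_0^{h_0}h^{z-1}Z(h)\,dh$ is admissible.

Write $\|\cdot\|_p$ for Schatten norms. By Lemma \ref{lcount}, $\|j\|_4^4=\Tr R^2=O(h^{-2})$. The polynomial $p_k(x)=1-(1-x)^k$ has no constant term, and by (a)
$$\|R-jp_k(S)j^*\|_2=\|j(1-S)^kj^*\|_2=O(h^{ck-1}).$$
So, up to $O(h^{ck-2})$, $Z(h)$ is a linear combination of the traces
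$$F_0(h)=\Tr\bigl(\iota^i\,(jS^mj^*)(jS^{m'}j^*)\bigr),\qquad i\in\{0,1\},\quad 1\leq m,m'\leq k .$$
The Mellin transform of the error is holomorphic for $\Re z>2-ck$ and bounded in closed strips there. As $k$ is arbitrary, it is enough to treat $F_0$.

Since $1_\eps$ commutes with $e$,
$$e^*Q_\eps^me=1_\eps\,j\,\bigl[S_\eps(D^*1_\eps D)S_\eps\cdots(D^*1_\eps D)S_\eps\bigr]\,j^*\,1_\eps .$$
The bracket is uniformly bounded and tends strongly to $S^m$. Because $\|j\|_4<\infty$, it follows that $e^*Q_\eps^me\to jS^mj^*$ in the Hilbert--Schmidt norm. Hence
$$F(h,\eps)=\Tr\bigl(\iota^i\,(e^*Q_\eps^me)(e^*Q_\eps^{m'}e)\bigr)$$
tends to $F_0(h)$, and it is $O(h^{-2})$ uniformly in $\eps$. This trace is the integral of a cyclic product of $m+m'\geq2$ kernels over $V^{m+m'}$. Cut $V$ into finitely many subanalytic Lipschitz graphs over plane sets and insert (c). Then $F$ is an integral as in Proposition \ref{pmellin}, which proves the claim.

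Now let $\zeta$ be the zeta function of $\Delta$ on the range of $\Pi$. For $1<\Re s<2$,
$$\int_0^\infty h^{2s-1}\sum_{\lambda_j>0}(1+h^2\lambda_j)^{-2}\,dh=\tfrac12\Gamma(s)\Gamma(2-s)\zeta(s).$$
The integral over $h>h_0$ is holomorphic for $\Re s<2$ and bounded in closed strips. So $\Gamma(s)\zeta(s)$ is meromorphic in $\C$ with poles in $\Lambda$. By Stirling's formula, $\zeta(s)=O(e^{4|\Im s|})$ in every vertical strip, for $|\Im s|\geq1$.

This bound improves by itself, because $\zeta$ is bounded on $\Re s=3/2$. For $L>0$ the function $\zeta(s)\exp(-2i(s-3/2)^2/L)$ is bounded on the boundary of the half-strip $3/2-L\leq\Re s\leq3/2$, $\Im s\geq1$. By Phragm\'en--Lindel\"of it is bounded inside. Thus
$$|\zeta(s)|\leq C_L\exp\bigl(4(3/2-\Re s)|\Im s|/L\bigr)$$
there, and by conjugation also in the lower half-strip. Taking $L$ large, we see that $\Gamma(s)\zeta(s)$ decays exponentially in any given strip. We may therefore move the contour in
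$$\sum_{\lambda_j>0}e^{-t\lambda_j}=\frac1{2\pi i}\int_{\Re s=3/2}\Gamma(s)\zeta(s)\,t^{-s}\,ds$$
arbitrarily far to the left, also after differentiating in $t$. The residues give \eqref{eqmain}. There are no poles in $\Re s>1$, so $\nu\geq-1$. \qed

\pf{Proof of Corollary \ref{cforms}}
By the $L^2$ Stokes theorem of \cite{G}, the Laplacian on functions has form domain $H^1(X_0)$. The Hodge star identifies the Laplacian on $2$-forms with that on odd functions on the orientation cover. This cover is a glued surface with an involution and has the same angles, so the preceding proof applies. The nonzero spectrum on $1$-forms is the union of the nonzero spectra in degrees $0$ and $2$, and the kernel is finite-dimensional by \cite{G}. \qed

\section{Basics on tame functions}\label{sectame}

We need three properties of tame functions.
\begin{enumerate}
\item[(T1)] They may be defined by cases on a finite subanalytic partition. They remain tame when dummy variables are added, and their almost everywhere defined partial derivatives are tame. This follows by induction on the definition.
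\item[(T2)] If $f(x,y)$ is subanalytic and integrable in $y$, then $\int f(x,y)\,dy$ is a polynomial in subanalytic functions of $x$ and their logarithms \cite{CLR}. Hence it is tame.
\item[(T3)] Let $u$ be tame and $\varphi>0$ subanalytic. If $u\asymp\varphi$, then $u^\nu=\varphi^\nu(u/\varphi)^\nu$ is tame for $\nu\in\Lambda$. If $u\geq0$ and $1+u\asymp\varphi$, then $e^{-u}$ is tame, being a smooth function of $(1+u)^{-1}\in[0,1]$.
\end{enumerate}

We also use the rectilinearization theorem in the form given by Cluckers and Miller \cite[Theorem 1.5 and the remark after it]{CM}. Let finitely many subanalytic functions on an open subanalytic set $\Omega$ be given. Then $\Omega$ is, up to a null set, a finite disjoint union of images of sets
$$W\times(0,1)^d\ni(v,y),\qquad W\text{ bounded and open},$$
under analytic diffeomorphisms with the following property. The Jacobian, and the pull-back of each given function that is not identically zero on the piece, has the form $y^au(v,y)$, where $a\in\Z^d$ and $u$ is analytic and nowhere zero on the closure of $W\times(0,1)^d$.

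\pf{Proof of Proposition \ref{pmellin}}
Rescale $x$ and $f$ by powers of $h\eps$. This gives a bounded tame function $f'$ on a bounded set $\Omega'$, and an integer $m$, such that
$$\Phi(z,w):=\iint h^{z-1}\eps^{w-1}F\,dh\,d\eps=\int_{\Omega'}h^{z-m}\eps^{w-m}f'$$
for large $\Re z$ and $\Re w$. Rectilinearize $h$, $\eps$ and the finitely many subanalytic functions from which $f'$ is built, and consider one piece. There $h=y^au_1$ and $\eps=y^bu_2$, with $a_i,b_i\geq0$ by boundedness. The exponents of the Jacobian are non-negative too, since it is integrable.

Let $\B$ be the algebra of functions $G(v,m_1(y_1),\dots,m_d(y_d))$, where $G$ is smooth on a Euclidean space and each $m_i$ is a finite tuple of functions $y_i^\nu(\log y_i)^k$ with $0<\nu\in\Lambda$. Taylor's formula in the arguments $m_i$ shows, for any $K$:
\begin{enumerate}
\item[($*$)] An element of $\B$ is a finite sum of terms $y_i^\nu(\log y_i)^k\,b$ with $0\leq\nu\in\Lambda$ and $b\in\B$, where $b$ is independent of $y_i$ if $\nu\leq K$.
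\end{enumerate}

We claim that a \emph{bounded} element of $(y_1\cdots y_d)^{-K}\B$, $K\in\mathbb N$, lies in $\B$. Apply ($*$) with $i=1$ and collect the terms with equal $(\nu,k)$. Letting $y_1\to0$ shows that those with $\nu<K$, or with $\nu=K$ and $k>0$, vanish identically. So the function lies in $(y_2\cdots y_d)^{-K}\B$. Repeating this for the other variables proves the claim.

The generators in part (a) of the definition of tameness lie in $\bigcup_K(y_1\cdots y_d)^{-K}\B$. By the claim this algebra is closed under the operation in part (b). It therefore contains $f'$, and since $f'$ is bounded, $f'\in\B$. So our piece contributes
$$\int y^{a(z-m)+b(w-m)}\,G_{z,w}\bigl(v,m_1(y_1),\dots,m_d(y_d)\bigr)\,dv\,dy$$
to $\Phi$, where $G_{z,w}$ includes the Jacobian and the factor $u_1^{z-m}u_2^{w-m}$. It is entire in $(z,w)$, and each of its derivatives grows polynomially in $|z|+|w|$ when the real parts stay bounded.

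Apply ($*$) to $G_{z,w}$ for every $i$ with $(a_i,b_i)\neq0$, with $K$ large. In the terms with $\nu\leq K$, integrate over $y_i$ explicitly. We find that on any given region $\Re z,\Re w>-L$ one has $\Phi=\Psi/P$. Here $\Psi$ is holomorphic, with polynomial growth for bounded real parts, and $P$ is a product of factors $a_iz+b_iw+\nu$ with $(a_i,b_i)\neq0$ and $\nu\in\Lambda$.

For large $\Re z$ the double integral defining $\Phi$ converges whenever $\Re w>0$. By dominated convergence,
$$\int_0^{h_0}h^{z-1}F_0(h)\,dh=\lim_{w\downarrow0}w\,\Phi(z,w).$$
Write $P=w^kP_1$ with $P_1(z,0)\not\equiv0$. The limit is zero if $k=0$. Otherwise, since it exists, it equals $\partial_w^{k-1}\Psi(z,0)/\bigl((k-1)!\,P_1(z,0)\bigr)$. The zeros of $P_1(z,0)$ lie in $\Lambda$, and Cauchy's estimate gives polynomial growth. \qed

\section{Local metric structure}\label{secmetric}

Let $V$ be a glued surface. Near $p\in\Sigma$ put $r=|x-p|$, measured with the ambient inner product at $p$. We use this function for $r<r_0$, with $r_0$ small, and extend it by the constant $r_0$ to the rest of $V$. It is subanalytic and Lipschitz. We write $|\theta-\theta'|$ for distance in $S^1=\R/2\pi\Z$.

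\begin{lemma}\label{lnormal}
On a punctured neighborhood of $p\in\Sigma$ there are locally bi-Lipschitz coordinates $(r,\theta)\in(0,r_0)\times S^1$, and there are $a,\alpha>0$ and a rational $\gamma\geq1$, such that the following holds with $\rho(r)=ar^\gamma$.
\begin{enumerate}
\item[(a)] $g=(1+O(r^\alpha))\,(dr^2+\rho(r)^2d\theta^2)$ almost everywhere, in the sense of quadratic forms.
\item[(b)] $\theta$, regarded as a function with values in $[0,2\pi)$, is tame.
\item[(c)] There is a subanalytic function $d_0(x,x')\asymp|r-r'|+\rho(\min(r,r'))\,|\theta-\theta'|$.
\end{enumerate}
\end{lemma}

\pf{Proof}
Freezing the ambient metric at $p$ changes $g$ by a factor $1+O(r)$. So we may assume that $p=0$ and that the ambient metric is Euclidean. The exponent $\alpha>0$ may decrease from line to line.

Cut the neighborhood along subanalytic arcs into finitely many sectors, analytic in their interior, with two properties. Each sector meets each small sphere transversally in one arc. On each sector the unit tangent $T$ of these arcs satisfies $|T_i|\geq N^{-1/2}$ for some fixed $i$. Parametrize the sector by the subanalytic map $\Psi(r,u)=r\psi(r,u)$, $0\leq u\leq1$, determined by
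$$|\psi|=1,\qquad \Psi_i=(1-u)\,b_0(r)+u\,b_1(r),$$
where $b_0,b_1$ are the values of $x_i$ at the ends of the arc.

We first show that $r\,\partial_r\psi=O(r^\alpha)$. By curve selection, the angle between $x/r$ and the tangent plane at $x$ tends to zero with $r$. Its supremum over a sphere is subanalytic in $r$, hence $O(r^\alpha)$. So $\nabla r=x/r+O(r^\alpha)$. Since $\partial_r\Psi=\nabla r/|\nabla r|^2+\kappa T$ for some function $\kappa$, we get
$$r\,\partial_r\psi=\partial_r\Psi-x/r=\kappa T+O(r^\alpha).$$
The $i$-th component of the left side is $O(r^\alpha)$, because $b_0/r$ and $b_1/r$ are bounded Puiseux series. Thus $\kappa=O(r^\alpha)$, as required.

As functions of $u$, the components of $r\,\partial_r\psi$ have a uniformly bounded number of monotonicity intervals. Their total variation is therefore $O(r^\alpha)$ as well. Let $\sigma$ be arc length along the circle $\{r=\text{const}\}$, counted from a fixed edge, and let $l(r)$ be the total length. Then $\sigma/r$ is a sum of integrals of $|\partial_u\psi|$ with respect to $u$, so at fixed $u$
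$$|r\,\partial_r(\sigma/r)|+|r\,\partial_r(l/r)|=O(r^\alpha).$$
Put $\theta=2\pi\sigma/l$. Then $l\,\partial_r\theta=O(r^\alpha)$ at fixed $u$. In the coordinates $(r,\theta)$ this gives
$$\partial_\theta=(l/2\pi)\,T,\qquad \partial_r=x/r+O(r^\alpha),$$
and $x/r$ is orthogonal to $T$.

Next, $l\asymp\sum|b_1-b_0|\asymp r^\gamma$ for a rational $\gamma\geq1$, where the sum runs over the sectors. By (T2), $l$ is a polynomial in $\log r$ whose coefficients are Puiseux series. Hence $l=2\pi ar^\gamma(1+O(r^\alpha))$, and (a) follows. Part (b) follows from (T2) and (T3).

For (c), replace the length element on each sector by the comparable element $|b_1-b_0|\,du$. This yields a subanalytic distance $\tilde d$ on each circle, comparable with $\rho(r)|\theta-\theta'|$. If $r\leq r'$, let $x''$ be the point at radius $r$ with the same sector and the same $u$ as $x'$. Then $\rho(r)|\theta'-\theta''|\leq C(r'-r)$, so we can take $d_0=r'-r+\tilde d(x,x'')$. \qed

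\medbreak
At a cone of $M$ the angle is $2\pi a$, and at a corner it is $\pi a$. So $1/a\in\Lambda$ whenever $\gamma=1$.

\begin{lemma}\label{lcount}
The set $\Sigma$ has capacity zero. For $r_1\leq r_0$, the Neumann Laplacian of $\{r<r_1\}$ has at most $C(1+r_1^2\lambda)$ eigenvalues below $\lambda$. The operator $\Delta$ has at most $C(1+\lambda)$ eigenvalues below $\lambda$.
\end{lemma}

\pf{Proof}
The area of $\{r<r_1\}$ is $O(r_1^2)$, so logarithmic cutoff functions give the first statement. The set $\{r<r_2\}$ near $p$ satisfies the Poincar\'e inequality with constant $Cr_2^2$. To see this, use Hardy's inequality with the increasing weight $\rho$ for the mean over circles, and the Poincar\'e inequality on the circles for the rest. Take $r_2=\min(r_1,c\lambda^{-1/2})$. The remainder of $\{r<r_1\}$ can be cut into $O(r_1^2\lambda)$ pieces, uniformly bi-Lipschitz to flat rectangles or cylinders of diameter at most $c\lambda^{-1/2}$. Neumann bracketing gives the second statement. The third follows by treating the compact part in the same way. \qed

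\begin{lemma}\label{lcharts}
There is $\mu>0$ with the following property. For small $\kappa>0$ and $r(y)\geq\kappa$ there is a bi-Lipschitz chart $\varphi_{y,\kappa}$ from a neighborhood of $y$ onto the disc of radius $\kappa^\mu$ in $\R^2$, with $\varphi_{y,\kappa}(y)=0$, in which $g$ is Euclidean up to a factor $1+\kappa$. The charts form a subanalytic family.
\end{lemma}

\pf{Proof}
First, $V\setminus\Sigma$ has a finite subanalytic atlas in which $g$ is continuous. On open triangles use the triangulation. Near an edge $s\mapsto b(s)$ write $x=b(s)+n$, with $n$ normal to the edge for the ambient inner product at $b(s)$. Use $(s,\pm|n|)$ as coordinates, the sign indicating the triangle. They are $C^1$ up to the edge on both sides, and from both sides the metric on the edge is $|b'(s)|^2ds^2+d|n|^2$.

Compose a chart containing $y$ with the affine map that sends $y$ to $0$ and whose linear part is the positive square root of the matrix of $g$ at $y$. Let $\varrho(y,\kappa)\leq1$ be the supremum of the radii of discs about $0$ on which one of these finitely many charts is defined and has distortion at most $1+\kappa$. For fixed $\kappa$ it is bounded below on the compact set $\{r\geq\kappa\}$. Its infimum over this set is a positive subanalytic function of $\kappa$, so it exceeds $\kappa^\mu$ for some $\mu$ and all small $\kappa$. Take the first chart that works. \qed

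\section{Construction of the parametrix}\label{secpar}

We prove Proposition \ref{ppar}. Fix rational numbers $\eta,\delta\in(0,1/4)$ such that $\mu\delta<1/2$, and such that $\gamma(1-2\eta)>1$ at every point of $\Sigma$ with $\gamma>1$. Put $\ell=h^{1-\eta}$.

We cover $V\setminus\Sigma$ by four families of patches $U_y$. Each family comes with cutoff functions $\tilde\chi_y$ and a measure $dm(y)$ on its parameters.
\begin{enumerate}
\item[(I)] \emph{Planes.} For $y\in V$ with $r(y)\geq h^\delta/2$, let $\varphi_y=\varphi_{y,h^\delta/2}$. Put $U_y=\{|\varphi_y|<\ell\}$, $\tilde\chi_y=(1-|\varphi_y|/\ell)_+$ and $dm=\ell^{-2}d\mathrm{vol}$.
\item[(II)] \emph{Cones.} For $y\in\Sigma$ with $\gamma=1$, put $U_y=\{r<2h^\delta\}$ and $\tilde\chi_y=\min(1,(2-rh^{-\delta})_+)$, with unit mass.
\item[(III)] \emph{Cylinders.} At a point of $\Sigma$ with $\gamma>1$, and for $h^{1-2\eta}<y<2h^\delta$, put $U_y=\{|r-y|<\ell\}$, $\tilde\chi_y=(1-|r-y|/\ell)_+$ and $dm=dy/\ell$.
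\item[(IV)] \emph{Tips.} For $y\in\Sigma$ with $\gamma>1$, put $U_y=\{r<2h^{1-2\eta}\}$ and $\tilde\chi_y=\min(1,(2-rh^{2\eta-1})_+)$, with unit mass.
\end{enumerate}
The charts in (I) have radius at least $h^{1/2}\gg\ell$. It follows that $\int 1_{U_y}\,dm\leq C$, that $|d\tilde\chi_y|\leq C/\ell$, and that $w=\int\tilde\chi_y^2\,dm\asymp1$. By (T2) and (T3), $\chi_y=w^{-1/2}\tilde\chi_y$ is tame in $(h,y,x)$. It satisfies
$$\int\chi_y^2\,dm=1,\qquad h\,|d\chi_y|\leq Ch^\eta .$$

To each patch we attach a positive self-adjoint operator $A_y$. We write $\E_y$ for its form domain, with the form $q_y$ as inner product and norm $\|\cdot\|_y$. In cases (I)--(III), $A_y=1+h^2\Delta_y$. Here $\Delta_y$ is the Laplacian of $\R^2$, of the infinite cone $dr^2+a^2r^2d\theta^2$, or of the infinite cylinder $dr^2+\rho(y)^2d\theta^2$, respectively. By Lemmas \ref{lnormal} and \ref{lcharts}, the model metric agrees with $g$ on $U_y$ up to a factor $1+O(h^c)$.

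In case (IV) put $s=r^{1-\gamma}/(a(\gamma-1))$, so that $dr^2+\rho^2d\theta^2=\rho^2(ds^2+d\theta^2)$. An element of $\E_y$ is a pair $(v^0,v^\perp)$. Here $v^0$ is a function of $r\in(0,\infty)$, and $v^\perp$ is a function of $(s,\theta)\in\R\times S^1$ with mean zero on each circle. The form is
$$q_y(v,v)=2\pi\int_0^\infty\bigl(h^2|\partial_rv^0|^2+|v^0|^2\bigr)\rho\,dr+h^2\int_{\R\times S^1}|dv^\perp|^2\,ds\,d\theta ,$$
and $A_y$ acts in the direct sum of $L^2(2\pi\rho\,dr)$ and the mean-zero part of $L^2(ds\,d\theta)$. On $U_y$ we identify $v$ with $v^0+v^\perp$. There $q_y$ differs from the form of the exact horn only by the omission of $\int|v^\perp|^2\rho\,dr\,d\theta$. This term is negligible:
\begin{equation}\label{eqperp}
\int_{U_y}|v^\perp|^2\rho\,dr\,d\theta\leq\sup_{U_y}\rho^2\int|\partial_\theta v^\perp|^2\,ds\,d\theta\leq Ch^c\|v\|_y^2,
\end{equation}
by the choice of $\eta$.

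In all four cases multiplication by $\chi_y$ maps $\E$ to $\E_y$ and $\E_y$ to $\E$. Write $\|u\|_{U_y}$ for the $L^2$ norm of $Du$ over $U_y$. For $u\in\E$ and $v\in\E_y$ we have
\begin{equation}\label{eqloc}
\|v\|_{U_y}\leq C\|v\|_y,\qquad |q(u,\chi_yv)-q_y(\chi_yu,v)|\leq Ch^c\|u\|_{U_y}\|v\|_y .
\end{equation}
Indeed, moving $\chi_y$ from $v$ to $u$ produces the term $h^2\int\langle d\chi_y,v\,du-u\,dv\rangle$, which gains a factor $h^\eta$. Replacing $q$ by $q_y$ then costs a factor $h^c$, by the closeness of the metrics and by \eqref{eqperp}.

Let $J_y:\E_y\to\E$ be multiplication by $\chi_y$, and define
$$S=\int J_yJ_y^*\,dm,\qquad S_\eps=\int J_y\bigl(e^{-\eps A_y}-e^{-A_y/\eps}\bigr)J_y^*\,dm .$$
By \eqref{eqloc}, $J_y^*u=\chi_yu+w_y$ with $\|w_y\|_y\leq Ch^c\|u\|_{U_y}$. Therefore
$$|q(Su-u,u')|=\Bigl|\int q(\chi_yw_y,u')\,dm\Bigr|\leq Ch^c\int\|u\|_{U_y}\|u'\|_{U_y}\,dm\leq Ch^c\|u\|\,\|u'\| .$$
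This is (a). Part (b) follows from the spectral theorem on $\E_y$ and dominated convergence.

Let $k_y(\tau;x,x')$ be the kernel of $e^{-\tau A_y}$ with respect to the model measure; in case (IV) it is the sum of the kernels on the two summands. Since $(e^{-\eps A}-e^{-A/\eps})A^{-1}=\int_\eps^{1/\eps}e^{-\tau A}d\tau$, the kernel of $DS_\eps D^*$ is
$$\int\!\!\int_\eps^{1/\eps}D_xD_{x'}\bigl[\chi_y(x)\,k_y(\tau;x,x')\,\chi_y(x')\bigr]\,d\tau\,dm(y).$$
In view of (T1), part (c) is a consequence of the following lemma, which thus completes the proof of Proposition \ref{ppar}.

\begin{lemma}\label{lkernel}
For $x,x'\in U_y$, the function $k_y(\tau;x,x')$ is tame in $(h,y,\tau,x,x')$. If $\eps<\tau<1/\eps$ and $r,r'>\eps$, then it is $O((h\eps)^{-C})$, together with its derivatives of order at most one in each of $x$ and $x'$.
\end{lemma}

\pf{Proof}
Up to the tame factor $e^{-\tau}$ we are dealing with heat kernels at time $t=h^2\tau$. Write $\phi=\theta-\theta'$. Smooth periodic functions of $\phi$ are bounded and tame, by Lemma \ref{lnormal}(b).

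\emph{The plane.} The Gaussian is tame by (T3), since the charts are subanalytic.

\emph{The cylinder.} After scaling, the kernel is $(4\pi t)^{-1/2}e^{-(s-s')^2/4t}\vartheta_t(\phi)$, where $\vartheta_t$ is the heat kernel of $S^1$. In case (III) we have $s=r/\rho(y)$. For $t\geq1$, $\vartheta_t(\phi)$ is a smooth function of $(1/t,\phi)\in[0,1]\times S^1$. For $t\leq1$,
$$\vartheta_t(\phi)=(4\pi t)^{-1/2}e^{-b(\phi)/4t}+G(t,\phi),\qquad G\in C^\infty([0,1]\times S^1),$$
where $b$ is smooth on $S^1$, equal to $\phi^2$ near $0$, and positive elsewhere. By (T3) it remains to see that $(s-s')^2+b(\phi)$ is comparable with a subanalytic function. Where $|s-s'|\geq1$, it is comparable with $(s-s')^2$. Where $|s-s'|\leq1$ we have $r\asymp r'$, and it is comparable with $d_0^2/\rho(r)^2$ by Lemma \ref{lnormal}(c).

This argument covers case (III) and also the second summand in case (IV), where one subtracts $1/2\pi$ from $\vartheta_t$.

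\emph{The first summand in case} (IV). With $z=rr'/2t$ and $\gamma'=(\gamma-1)/2\in\Q$, the heat kernel is a constant multiple of
$$t^{-1}(rr')^{-\gamma'}e^{-(r-r')^2/4t}\,e^{-z}I_{\gamma'}(z).$$
For $z\leq1$, $e^{-z}I_{\gamma'}(z)$ is $z^{\gamma'}$ times a smooth function of $z$. For $z\geq1$ it is $z^{-1/2}$ times a smooth function of $1/z\in[0,1]$.

\emph{The cone.} The heat kernel is $t^{-1}e^{-(r-r')^2/4t}B(z,\phi)$, see \cite{Ch}, where
$$B(z,\phi)=\frac{e^{-z}}{4\pi a}\sum_{n\in\Z}I_{|n|/a}(z)\,e^{in\phi}.$$
The power series of the Bessel functions show that $B$ is an entire function of $z$, $z^{1/a}\cos\phi$ and $z^{1/a}\sin\phi$. For $z\leq1$ these three functions are bounded and tame, as $1/a\in\Lambda$.

For $z\geq1$, note that $2zB(z,\phi)$ is the heat kernel at time $1/2z$ between two points of the circle $r=1$. The cone is smooth and flat near this circle. By the locality of the heat kernel for small times,
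$$B(z,\phi)=(4\pi)^{-1}e^{-zb(\phi)/2}+G(1/z,\phi),\qquad G\in C^\infty([0,1]\times S^1),$$
where now $b=4\sin^2(a\phi/2)$ near $0$ and $b>0$ elsewhere. The first term contributes the Gaussian with exponent $-((r-r')^2+rr'b(\phi))/4t$. It is tame by (T3), because $(r-r')^2+rr'b(\phi)\asymp d_0^2$.

The bounds are read off from the same formulas, using $|dr|\leq C$ and $|d\theta|\leq C/\rho(r)$. \qed

\section{The contribution of a horn}\label{sechorn}

Here we prove Theorem \ref{thorn}. The metric is now smooth except at the ends over the singular points of $X$, and $r$ refers to these ends only. The Gauss curvature $K$ is integrable by \cite{G}. It is subanalytic and continuous on $X_0$, so $|K|\leq Cr^{-C}$. Let $\eta>0$ be small and $\ell=h^{1-\eta}$. For $B\subset X_0$ put $Z(B)=\Tr(1_BR^2)$. We use two comparison principles.

First, $Z(B)$ changes only by $O(h^\infty)$ if $X_0$ is replaced by another surface that contains an isometric copy of the $2\ell$-neighborhood of $B$ and has $O(1+\lambda)$ Neumann eigenvalues below $\lambda$. Indeed, $(1+h^2\xi^2)^{-2}$ is the sum of a function whose Fourier transform is supported in $(-\ell,\ell)$ and a function that is $O(h^\infty)(1+|\xi|)^{-4}$. The claim follows from finite propagation speed \cite{CGT}, which also holds for measurable metrics \cite{Si}.

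Second, if the metric of a surface is changed by a factor $1+O(\kappa)$, with $\kappa$ small, then $R=jj^*$ becomes $j(1+O(\kappa))j^*(1+O(\kappa))$. So $Z(B)$ changes by $O(\kappa\Tr R^2)$.

Suppose that the $2\ell$-neighborhood of $B$ embeds with distortion $1+O(\kappa)$ in a flat torus of diameter $O(\ell)$. Together, the two principles show that $Z(B)$ may then be computed on the torus, with error $O(\kappa h^{-2\eta})+O(h^\infty)$.

We now estimate $Z(B)-\Area(B)/4\pi h^2$ in three regions. Let $C_1$ be a large constant.

\emph{The tips} $\{r<C_1\ell\}$. Compare with the Neumann problem on $\{r<3C_1\ell\}$. By Lemma \ref{lcount}, the contribution is $O(h^{-2\eta})$.

\emph{The thin part of a horn}, $C_1\ell\leq r\leq r_1$, where $\rho(r_1)=C_1\ell$. Cut it into annuli of width $\asymp\ell$. Near the annulus at radius $r$, the metric is that of a flat cylinder up to a factor $1+O(r^\alpha+\ell/r)$. On the cylinder of radius $\rho$, the heat trace per unit length exceeds the area term by
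$$E(t,\rho)=\frac\rho t\sum_{k\geq1}e^{-\pi^2k^2\rho^2/t}.$$
Put $\hat f(h)=\int_0^\infty\tau e^{-\tau}f(h^2\tau)\,d\tau$, so that $Z(X_0)=\hat\Theta$. Summing over the annuli, we find that the thin part contributes
$$\int_0^\infty\hat E(h,\rho(r))\,dr+O\bigl(\ell^{-1}r_1^{1+\alpha}h^{-2\eta}+h^{-3\eta}\bigr).$$
Here we have extended the range of integration, which is harmless because $\hat E\leq Ch^{-1}e^{-c\rho/h}$. The first error term is $O(h^{-1+(1+\alpha)/\gamma-C\eta})$. With $l=2\pi a$, termwise integration gives
$$\int_0^\infty E(t,ar^\gamma)\,dr=c_\gamma\,l^{-1/\gamma}\,t^{-\frac12+\frac1{2\gamma}} .$$

\emph{The rest.} By Lemma \ref{lnormal} it can be cut into $O(\ell^{-2})$ sets $B$ of diameter at most $\ell$ with the following property. The $20\ell$-neighborhood of $B$ lies in a set $\Omega_B$ which is uniformly bi-Lipschitz to a disc of radius $\ell$, and the $\Omega_B$ have bounded overlap.

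Solve $\Delta\varphi=-K$ in $\Omega_B$ with zero boundary values. Then $e^{2\varphi}g$ is flat. The Green function of $\Omega_B$ is at most $C\log(C\ell/\mathrm{dist})$, see \cite{LSW}, and $|K|\leq h^{-C}$ on $\Omega_B$. Splitting the Green integral at a distance equal to a high power of $h$, we get
$$\sup|\varphi|\leq\kappa_B:=C\log(1/h)\int_{\Omega_B}|K|+h^{10}.$$
If $\kappa_B$ is small, the developing map of the flat metric embeds the $2\ell$-neighborhood of $B$ in the plane with distortion $1+O(\kappa_B)$. So $B$ contributes $O(\kappa_Bh^{-2\eta})$. If $\kappa_B$ is not small the same bound holds, by comparison with the Neumann problem on $\Omega_B$. Since $\sum\kappa_B=O(\log(1/h))$, this region contributes $O(h^{-3\eta})$.

As $\eta$ is arbitrary, we have proved the assertions of Theorem \ref{thorn} in transformed form, with error $O(h^{-\eps})$ for every $\eps>0$ when there is no horn. The transform $f\mapsto\hat f$ sends $t^\nu(\log t)^k$ to $\Gamma(2+\nu)h^{2\nu}(\log h^2)^k$ plus terms with lower powers of the logarithm, and $\Gamma(2+\nu)\neq0$. Comparison with the expansion \eqref{eqmain} finishes the proof. \qed

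\section{Failure in dimension three}\label{secthree}

To prove Theorem \ref{tthree}, consider
$$Y=\{(x,y,w,v)\in\C^2\times\R^2:\ xy=w^4,\ |x|^2+|y|^2+w^2+v^2=1\}.$$
Put $r^2=|x|^2+|y|^2+w^2$. The set $\{xy=w^4\}$ is smooth off the origin, and its weighted Euler field is transversal to the spheres. So $Y$ is a smooth threefold outside the two points where $r=0$. Let $Y_0$ be the smooth part. The isometry $\sigma(x,y,w,v)=(y,x,-w,v)$ exchanges $Y^+=\{|x|>|y|\}$ and $Y^-=\{|x|<|y|\}$, and $|p-\sigma p|\geq r(p)$ on $Y$.

Near a singular point, $Y^+$ is a graph with bounded gradient over $\{|x|>w^2\}\subset\C\times\R$. This set satisfies a uniform cone condition, with cones pointing away from the $w$-axis. Hence the Sobolev inequality $H^1(Y_0)\subset L^6$ holds. It implies \cite{D} that the spectrum is discrete and that the heat kernel satisfies
\begin{equation}\label{eqgauss}
H_t(p,p')\leq Ct^{-3/2}e^{-c|p-p'|^2/t}\qquad(t\leq1).
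\end{equation}
Also $\mathrm{vol}\{r<r_1\}=O(r_1^3)$, and the singular points have capacity zero. Let $G=(\Delta+\lambda)^{-1}$ and
$$T(\lambda)=\lambda^2\Tr(\sigma G^2)=\lambda^2\int_0^\infty te^{-\lambda t}\int_{Y_0}H_t(p,\sigma p)\,dp\,dt .$$

\begin{lemma}\label{lneck}
As $\lambda\to\infty$, $T(\lambda)\to0$ and $T(\lambda)\geq c\exp(-C\sqrt{\log\lambda})$.
\end{lemma}

\pf{Proof}
Let $u=\lambda G1_{Y^-}$, so that $0\leq u\leq1$. Define $f=1$ on $Y^-$ and where $|w|\geq1/4$. On the rest of $Y^+$ put
$$f=\max\bigl(0,\ 2\log|x|/\log|w|-3,\ 8|w|-1\bigr).$$
With $\omega=e^{-\sqrt\lambda|w|}$, integration over $x$ first gives
$$\int_{Y^+}(|df|^2+\lambda f^2)\,\omega=O(\lambda^{-1/2}/\log\lambda).$$
Test the equation for $u$ with $(u-f)_+\omega$, which vanishes on $Y^-$, and use $|d\omega|\leq\sqrt\lambda\,\omega$. This bounds $\int(|d(u-f)_+|^2+\lambda(u-f)_+^2)\,\omega$ by a constant times the last integral. Hence
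\begin{equation}\label{equ}
\int_{Y^+}u^2\omega=O(\lambda^{-3/2}/\log\lambda).
\end{equation}
For $p\in Y^+$, the semigroup property, the symmetry $\sigma$ and \eqref{eqgauss} give
$$H_t(p,\sigma p)\leq Ct^{-3/2}\,(e^{-t\Delta/2}1_{Y^-})(p).$$
So for fixed $L$, the part of $T$ coming from $r\leq L\lambda^{-1/2}$ and $1/(L\lambda)\leq t\leq1$ is at most $C_L\lambda^{3/2}\int_{Y^+\cap\{r\leq L\lambda^{-1/2}\}}u$. This tends to zero by \eqref{equ}. By \eqref{eqgauss}, the remaining part is uniformly small for large $L$ and $\lambda$. Thus $T\to0$.

For the lower bound let
$$E=\{v>0,\ 1<\sqrt\lambda|w|<2,\ \sqrt\lambda\max(|x|,|y|)<2\},\qquad B=E\cap\{\sqrt\lambda|x|>1\}.$$
After rescaling by $\sqrt\lambda$, the metric converges smoothly to the Euclidean one on a fixed connected neighborhood of $B$. So $G(p,p')\geq k:=c\sqrt\lambda$ on $B\times B$.

Fix $p\in B$. The function $\min(G(p,\cdot),k)=ke^F$ is a positive supersolution of $\Delta+\lambda$, and $F=0$ on $B$. As in Moser's logarithmic estimate, test with $\psi^2e^{-F}$, where $\psi$ is a cutoff function at scale $\lambda^{-1/2}$ that equals $1$ on $E$. This gives
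$$\int_E|dF|^2\leq C\int(|d\psi|^2+\lambda\psi^2)=O(\lambda^{-1/2}).$$
Write $x=e^{s+i\phi}$. Up to a bounded factor, each slice $w=\text{const}$ of $E$ is conformal to a flat cylinder in $(s,\phi)$ of length $O(\log\lambda)$, with one end in $B$ and the other in $\sigma B$. By Cauchy--Schwarz and the coarea formula,
$$\iint\sup_sF^2\,d\phi\,dw\leq C\lambda^{-1/2}\log\lambda .$$
So the mean of $|F|$ over $\sigma B$ is $O(\sqrt{\log\lambda})$. By Jensen's inequality, the mean of $G(p,\cdot)$ over $\sigma B$ is at least $k\exp(-C\sqrt{\log\lambda})$. Finally
$$T\geq\lambda^2\int_B\int_BG(p',p)\,G(p,\sigma p')\,dp'\,dp\geq(\lambda k\,\mathrm{vol}B)^2\exp(-C\sqrt{\log\lambda}),$$
and $\lambda k\,\mathrm{vol}B\asymp1$. \qed

\pf{Proof of Theorem \ref{tthree}}
We realize $Y/\sigma$ algebraically. Split $\R^6$ into the $(-1)$- and $(+1)$-eigenspaces of $\sigma$, with orthonormal coordinates $\xi,\xi'\in\R^3$. On $\{\xi\neq0\}\supset Y_0$ the map
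$$(\xi,\xi')\mapsto(P,b,\xi')=\Bigl(\frac{\xi\xi^T}{\sqrt2\,|\xi|},\ \frac{|\xi|}{\sqrt2},\ \xi'\Bigr)$$
is an isometric immersion that identifies exactly $\xi$ with $-\xi$. The equations of $Y$ are polynomials in $\xi'$ and $\xi\xi^T=2bP$. Together with $P=P^T$, $P^2=bP$ and $\operatorname{tr}P=b$, they define a compact real algebraic set $Y'$. It is the union of the image of $Y$ and its reflection under $(P,b)\mapsto(-P,-b)$, and these meet only at the two singular points. So the smooth part of $Y'$ consists of two copies of $Y_0/\sigma$, and
$$\zeta_{Y'}(s)-\zeta_Y(s)=\Tr\bigl(\sigma\Delta^{-s}|_{(\ker\Delta)^\perp}\bigr).$$
Up to a function meromorphic in $\Re s<2$, the product of this difference with $\Gamma(s)\Gamma(2-s)$ equals
$$I(s)=\int_1^\infty\lambda^{-s-1}T(\lambda)\,d\lambda .$$
By Lemma \ref{lneck}, the integral converges for $s>0$ and diverges for $s<0$. Since $T\geq0$, Landau's theorem shows that $I$ is singular at $0$. The singularity is not a pole, because $T\to0$ implies $sI(s)\to0$ as $s\downarrow0$. Hence at least one of $Y$ and $Y'$ has the asserted property. \qed

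\end{document}
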